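# Polynomial corrections to the growth of branched polymers and Mayer coefficients in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume of branched polymers with $n$ monomers is predicted to equal a pure exponential times a power of $n$. Upper bounds of this form are classical. Lower bounds that hold at every $n$ have been confined to exactly solved and high-dimensional models. We prove such a bound for continuum branched polymers in all dimensions. More generally, the Mayer coefficients of any homogeneous repulsive gas satisfy $2^{-59}n^{-18}\le |b_n|R^{n-1}\le 4e\log(en)$, where $R$ is the radius of convergence. The proof (i) represents the coefficients through a multitype Poisson branching process, and (ii) prunes a large tree to a prescribed size, weighting it by the probability that the deleted branches would have been absent. As consequences, we obtain a polynomial lower bound for directed lattice animals and a fully polynomial randomized approximation scheme for Mayer coefficients and polymer volumes.

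## 1. Introduction

Many models of random connected objects are believed to obey a law of the form
$$Z_n\approx \alpha^n n^{-\theta},$$
where $Z_n$ is the number or volume of objects of size $n$ and the exponent $\theta$ depends only on the dimension (Parisi and Sourlas, 1981). The weakest quantitative form of this prediction is that $Z_n/\alpha^n$ lies between two powers of $n$. For branched polymers the upper bound is the easier half, because two polymers can be joined into one.

The lower bound is harder, because a polymer cannot usually be cut into two parts of *prescribed* sizes. Reaching a given size takes about $\log n$ cuts, and the standard estimates lose a power of $n$ at each cut. This leads to bounds of the form $\alpha^n n^{-C\log n}$ (Janse van Rensburg, 1992). Inequalities for generating functions avoid the loss, but they control only averages over $n$.

In this paper, we prove a polynomial lower bound at every $n$ for continuum branched polymers in every dimension. By the dimensional reduction of Brydges and Imbrie (2003), it suffices to study the Mayer coefficients of a repulsive gas. The argument has two steps. We first show that these coefficients give the size distribution of a Poisson branching process. We then prune a large tree to exactly $n$ vertices and account for the deleted branches by a weight. Cuts at different scales draw on one common budget of order $\log n$, so all of them together cost a single power of $n$.

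Section 2 reviews earlier work and Section 3 defines the models. Section 4 describes the method and Section 5 states the results. Sections 6 and 7 discuss what remains open. All proofs are in the Appendix.

## 2. Related work

For repulsive gases, Groeneveld (1962) showed that the Mayer coefficients alternate in sign and located their radius of convergence within a factor $e$. Penrose (1963) bounded this radius in terms of individual coefficients. Our upper bound is of this classical type, and we claim no novelty for it. Lai and Fisher (1995) argued that the leading singularity has a universal exponent.

Brydges and Imbrie (2003) identified the hard-sphere coefficients in dimension $d-2$ with polymer volumes in dimension $d$. This determines the volumes for $d=2,3$, where Kenyon and Winkler (2009) also gave exact samplers. We know of no earlier polynomial lower bound at every $n$ that covers the remaining dimensions.

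On lattices, Hara and Slade (1992) established $\theta=5/2$ for trees in high dimensions. In general dimension, there are polynomial upper bounds (Madras, 1995) and mean-field lower bounds on generating functions (Bovier, Fröhlich and Glaus, 1986). The pointwise lower bounds are quasi-polynomial (Janse van Rensburg, 1992; Bui, 2024).

Several of our tools are borrowed. The recursion in Lemma 1 is an interpolated version of one due to Michelen and Perkins (2023); see Scott and Sokal (2005) for the lattice case. Lemma 4 is a branching-process form of the tree-graph bound of Aizenman and Newman (1984). Visiting the largest subtree last is the heavy-path idea of Sleator and Tarjan (1983). The new ingredient is the combination of Lemmas 5 and 6.

Standard numerical methods for cluster integrals take time exponential in $n$ (Wheatley, 2013). Our algorithm is a form of population dynamics (Mézard and Parisi, 2001) with inverse probability weights (Horvitz and Thompson, 1952). Reuse of samples across stages also underlies the counting algorithm of Arenas et al. (2021).

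## 3. Models

### 3.1 Repulsive gases

Let $(\mathcal X,dx)$ be a $\sigma$-finite standard Borel space with a base point $o$. A pair potential $\phi$ is encoded by $f=1-e^{-\phi}$. We make the following assumptions.

- **A.1** The function $f:\mathcal X^2\to[0,1]$ is measurable and symmetric.
- **A.2** The measure-preserving bijections that preserve $f$ act transitively on $\mathcal X$.
- **A.3** $0<\int f(o,x)\,dx<\infty$.

Examples are hard spheres in $\mathbb R^D$, with $f(x,y)=1\{|x-y|<1\}$, and the hard-core model on any locally finite transitive graph. In the latter case $dx$ is counting measure, and $f(x,y)=1$ exactly when $x$ and $y$ are equal or adjacent.

The Mayer coefficients are
$$b_n=\frac1{n!}\int U(o,x_2,\dots,x_n)\,dx_2\cdots dx_n,\qquad U(x_1,\dots,x_n)=\sum_{G}\prod_{ij\in G}\big(-f(x_i,x_j)\big),$$
where $G$ ranges over the connected graphs on $\{1,\dots,n\}$. Let $R$ be the radius of convergence of $\sum b_nz^n$, and put
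$$c_n=(-1)^{n-1}nb_n,\qquad \tau(z)=\sum_{n\ge1}c_nz^{n-1},\qquad \log\tau(z)=\sum_{k\ge1}\ell_kz^k .$$
Rescaling $dx$ does not change $c_nR^{n-1}$. Except in the two corollaries, we therefore assume $\int f(o,x)\,dx=1$.

### 3.2 Branched polymers and directed animals

A branched polymer in $\mathbb R^d$ consists of a tree on $\{1,\dots,n\}$ and points $y_1=0,y_2,\dots,y_n$. Points joined by an edge are at distance $1$, and all other pairs are at distance at least $1$. Give each edge vector the surface measure of the unit sphere, and let $Z_n$ be the total volume divided by $n!$. Brydges and Imbrie (2003) proved that, for $d\ge2$,
$$Z_n=(-2\pi)^{n-1}b_n, \tag{1}$$
where $b_n$ is the coefficient for hard spheres of diameter $1$ in $\mathbb R^{d-2}$.

Consider also the directed lattice with arcs $(x,t)\to(x\pm e_i,t+1)$, where $x\in\mathbb Z^D$. A directed animal is a finite set of sites that contains the origin and in which every site can be reached from the origin along arcs inside the set. Let $a_n$ be the number of directed animals with $n$ sites.

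## 4. Methods

### 4.1 Pruning and reweighting

For each $z<R$ we construct a random rooted tree $T$ with
$$\mathbb P(|T|=n)=c_nz^{n-1}/\tau(z).$$
The branches at a vertex form a Poisson process whose law depends on the ancestry of that vertex. Whatever the ancestry, the mean number of branches of size $k$ is at most $\ell_kz^k$. We can choose $z$ so that $\mathbb P(|T|\ge n)\ge1/(64n)$ while $\sum_k\ell_kz^k=O(\log n)$.

Explore $T$ depth first, visiting smaller branches before larger ones, and keep the first $n$ vertices. Let $\Lambda$ be the total intensity of the branches that this rule would discard. Lemma 5 shows that
$$n\,\mathbb P(|T|=n)\ \ge\ \mathbb E\big[e^{-\Lambda}\,;\,|T|\ge n\big].$$
Discarded branches from any one dyadic size class hang from at most two vertices. Lemma 6 uses this fact to show that $\Lambda$ is of order $\log n$.

### 4.2 Estimating the coefficients

Suppose that $\mathcal X=\mathbb R^D$ and $f(x,y)=f(x-y)$, so that $f$ is a probability density. Algorithm 1 updates a measure $\nu$ on multisets of at most $n$ points. We write $|\nu|$ for its total mass.

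> **Algorithm 1.** Input: $n$, $z$, a sample size $N$ and a threshold $L$. Set $\nu_0=0$. For $h=0,\dots,n-1$:
>
> 1. Abort if $|\nu_h|>L+1$.
> 2. Independently for $i=1,\dots,N$, draw $y\sim f$, $s\sim\mathrm{Unif}[0,1]$, and a Poisson process of multisets with intensity $\nu_h$. Let $X$ be the union of these multisets, with multiplicity. Set
> $$B_i=\{y\}\cup(y+X),\qquad W_i=1\{|B_i|\le n\}\prod_{x\in X}\big(1-sf(y+x)\big).$$
> 3. Set $\nu_{h+1}=ze^{|\nu_h|}N^{-1}\sum_iW_i\delta_{B_i}$.
>
> Output: the $\nu_n$-mass of the multisets of size $k$, as an estimate of $\ell_kz^k$, for each $k\le n$.

These estimates have small additive error. The pointwise lower bound turns this into a relative error for $c_n$.

## 5. Results

**Theorem 1.** *Under A.1–A.3, for every $n\ge1$,*
$$2^{-59}\,n^{-17}\ \le\ c_nR^{n-1}\ \le\ 4e\,n\log(en).$$

The constants depend on neither the space nor the potential.

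**Corollary 1.** *For every $d\ge2$ there is $\alpha_d>0$ such that, for all $n\ge1$,*
$$2^{-59}n^{-18}\le Z_n/\alpha_d^{\,n-1}\le4e\log(en).$$

**Corollary 2.** *For every $D\ge1$ there are $\alpha,\kappa>0$ such that $\kappa\,n^{-76}\alpha^n\le a_n\le\alpha^n$ for all $n\ge1$.*

**Theorem 2.** *In the setting of Section 4.2, there is a randomized algorithm that, given $n$ and $\varepsilon\in(0,1)$, estimates $b_n$ within relative error $\varepsilon$ with probability at least $3/4$. The expected number of draws from $f$, evaluations of $f$, and real or vector operations is bounded by a polynomial in $n$ and $1/\varepsilon$. This polynomial does not depend on $D$ or $f$.*

By (1), Theorem 2 also approximates the polymer volumes $Z_n$ in every dimension.

## 6. Limitations

We do not prove that the exponent $\theta$ exists, and our exponents are far from optimal. Mean-field theory suggests that $17$ in Theorem 1 can be replaced by $3/2$. The polynomial in Theorem 2 has high degree, and the theorem assumes exact real arithmetic.

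The polynomial lower bound for polyominoes and other undirected lattice animals remains open. Our proof needs sibling branches to be independent. Dimensional reduction supplies this independence in the continuum, and we know of no substitute on $\mathbb Z^d$.

## 7. Discussion

The pruning argument uses only two properties of the tree. Branches are Poisson, and their intensities at all vertices are dominated by one sequence with sum $O(\log n)$. It therefore applies to other branching structures with these properties. Reaching the exponent $3/2$ would require a pruning rule that does not lose a constant factor at every scale.

## Appendix: Details and proofs

### A. The branching representation

For measurable $a:\mathcal X\to[0,1]$, define the formal series
$$\tau(z;x,a)=\sum_{n\ge1}\frac{(-z)^{n-1}}{(n-1)!}\int U(x,x_2,\dots,x_n)\prod_{i=2}^na(x_i)\,dx_i .$$
Each integral converges absolutely, because each connected graph contains a spanning tree. By A.2, $\tau(z;x,1)=\tau(z)$. Define $c_k(x,a)$ and $\ell_k(x,a)$ from this series as in Section 3.1, and put $a_{x,s}=a\cdot(1-sf(x,\cdot))$.

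**Lemma 1.** *We have*
$$\ell_k(x,a)=\int_0^1\!\!\int a(y)f(x,y)\,c_k(y,a_{x,s})\,dy\,ds. \tag{2}$$
*Moreover, $c_k(x,a)$ and $\ell_k(x,a)$ are nonnegative and nondecreasing in $a$.*

*Proof.* By dominated convergence, it suffices to prove (2) for integrable $a$. Let
$$\Xi(a)=\sum_{n\ge0}\frac{(-z)^n}{n!}\int\prod_{i<j}\big(1-f(x_i,x_j)\big)\prod_ia(x_i)\,dx_i .$$
Expanding the products into graphs and isolating the component of $x$ gives $\Xi(a_{x,1})=\tau(z;x,a)\,\Xi(a)$. Differentiating coefficientwise and applying this identity at $y$ yields
$$\frac d{ds}\Xi(a_{x,s})=z\,\Xi(a_{x,s})\int a(y)f(x,y)\,\tau(z;y,a_{x,s})\,dy .$$
Dividing by $\Xi(a_{x,s})$ and integrating over $s$ proves (2).

The second claim follows by induction from $c_1=1$. Indeed, (2) passes both properties from $c_k$ to $\ell_k$, and $c_{k+1}$ is a polynomial in $\ell_1,\dots,\ell_k$ with nonnegative coefficients. ∎

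**Lemma 2.** *We have $1/e\le R\le1$, and the upper bound of Theorem 1 holds. For $z=R-\delta\in[0,R)$,*
$$\tau(z)\le(2/\delta)\log(2/\delta). \tag{3}$$

*Proof.* For $a=1$ we have $1-s\le a_{x,s}\le1$, and $c_k(y,1-s)=(1-s)^{k-1}c_k$. Lemma 1 therefore gives $c_k/k\le\ell_k\le c_k$. By the second inequality, $z\tau(z)$ is dominated coefficientwise by the solution of $w=ze^w$. Hence $R\ge1/e$.

Let $P(z)=\sum_kc_kz^k/k$. The first inequality gives $P'=\tau\ge e^P$ on $[0,R)$, that is, $(e^{-P})'\le-1$. Integrating from $z$ to $R$ shows that $R\le1$ and $P(R-\delta)\le\log(1/\delta)$. Since $\tau$ is increasing, $(\delta/2)\,\tau(R-\delta)\le P(R-\delta/2)$, which proves (3).

For $n\ge2$, take $z=R(1-1/n)$. Then $c_nR^n\le4c_nz^n\le4nP(z)\le4n\log(en)$. Dividing by $R\ge1/e$ gives the upper bound. The case $n=1$ is trivial. ∎

Fix $0<z<R$. A *type* is a finite sequence $\xi=(x_0;s_1,x_1;\dots;s_h,x_h)$ with $x_0=o$ and $s_i\in[0,1]$. Put
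$$a_\xi=\prod_{i=1}^h\big(1-s_if(x_{i-1},\cdot)\big).$$
Write $\tau_\xi$, $c_k(\xi)$ and $\ell_k(\xi)$ for the quantities attached to $(x_h,a_\xi)$. The children of a vertex of type $\xi$ have types $\xi'=(\xi;s,y)$. They form a Poisson process with intensity
$$Q(\xi,d\xi')=z\,\tau_{\xi'}(z)\,a_\xi(y)f(x_h,y)\,dy\,ds,$$
and they reproduce independently. By (2), the total intensity is $\log\tau_\xi(z)$, which is finite.

Let $T$ be the resulting tree. Its root has type $(o)$ unless a subscript indicates otherwise. A *branch* is a child together with all its descendants.

**Lemma 3.** *We have $\mathbb P_\xi(|T|=k)=c_k(\xi)z^{k-1}/\tau_\xi(z)$, so $T$ is almost surely finite. The branches of size $k$ at a vertex of type $\xi$ have total intensity $\ell_k(\xi)z^k\le\ell_kz^k$.*

*Proof.* Suppose that the first formula holds for all types and all sizes $j<k$. By (2), the branches of size $j<k$ have intensity $\ell_j(\xi)z^j$. The Poisson probabilities then give
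$$\mathbb P_\xi(|T|=k)=\tau_\xi(z)^{-1}\,[u^{k-1}]\exp\Big(\sum_{j<k}\ell_j(\xi)z^ju^j\Big)=\frac{c_k(\xi)z^{k-1}}{\tau_\xi(z)} .$$
These probabilities sum to one. The final inequality is the monotonicity in Lemma 1. ∎

**Lemma 4.** *Let $\chi=\mathbb E|T|$. Then $ze^{1/(4\chi^2)}\le R$ and $\mathbb E|T|^2\le8\chi^3$.*

*Proof.* Let $m_\xi=\mathbb E_\xi|T|$. By Lemma 3, $m_\xi=1+\sum_kk\ell_k(\xi)z^k\le\chi<\infty$. We also have $m_\xi=1+\int m_{\xi'}Q(\xi,d\xi')$.

Put $t=1/(4\chi^2)$, and let $T_h$ consist of the vertices of depth at most $h$. We claim that $\mathbb E_\xi e^{t|T_h|}\le1+2tm_\xi$ for all $\xi$ and $h$. For $h=0$ this follows from $e^t\le1+2t$. If it holds for $h$, the exponential formula for Poisson processes gives
$$\mathbb E_\xi e^{t|T_{h+1}|}\le e^{t+2t(m_\xi-1)}\le1+(2tm_\xi-t)+4t^2\chi^2=1+2tm_\xi .$$
Here we used $e^u\le1+u+u^2$ on $[0,1]$.

Letting $h\to\infty$ yields $\mathbb Ee^{t|T|}\le1+2t\chi$. In particular $\tau(ze^t)<\infty$, which proves the first claim. The second follows from $1+t\chi+\tfrac12t^2\,\mathbb E|T|^2\le1+2t\chi$. ∎

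### B. Pruning

Order the branches at each vertex by increasing size. Break ties by the last coordinate $s$ of the child's type, which almost surely takes distinct values. Let $r(v)$ be the position of the vertex $v$ in the resulting depth-first order, with the root in position $1$.

Let $u_0,\dots,u_h=v$ be the path from the root to $v$, with types $\xi_0,\dots,\xi_h$. We use the following notation.

- $\omega_i$ is the set of branches at $u_i$, other than the one containing $v$.
- $N_i$ is the size of the subtree rooted at $u_i$.
- $D_h$ is the set of all possible branches. For $i<h$, $D_i$ is the set of possible branches that would come after the branch containing $v$.
- $\lambda_i$ is the intensity of $D_i$ at type $\xi_i$, and $\Lambda(v)=\sum_i\lambda_i$.

Given the types on the path, $D_i$ is determined by $\omega_{i+1},\dots,\omega_h$. For $i<h$, its members have size at least $N_{i+1}$. Writing $\|\omega\|$ for the total number of vertices in a set of branches, we have
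$$|T|=h+1+\sum_i\|\omega_i\|,\qquad r(v)=h+1+\sum_i\|\omega_i\setminus D_i\| .$$

The Mecke equation states that $\mathbb E\sum_{p\in\omega}g(p,\omega)=\int\mathbb E\,g(p,\omega\cup\{p\})\,\rho(dp)$ for $g\ge0$ and a Poisson process $\omega$ with intensity $\rho$ (Last and Penrose, 2017, Theorem 4.1). Applying it once per generation gives, for $F\ge0$,
$$\mathbb E\sum_{v\in T}F(T,v)=\sum_{h\ge0}\int\prod_{i=1}^hQ(\xi_{i-1},d\xi_i)\ \mathbb E^{*}F . \tag{4}$$
Under $\mathbb E^*$ the path is fixed, and $\omega_0,\dots,\omega_h$ are independent Poisson processes of branches at the types $\xi_0,\dots,\xi_h$. Taking $F=1$ shows that the measure on paths in (4) has total mass $\chi$.

**Lemma 5.** $\displaystyle\ \mathbb E\sum_{v\in T}1\{r(v)=n\}\,e^{-\Lambda(v)}\le n\,\mathbb P(|T|=n).$

*Proof.* Fix the path, and let $(\eta_i)$ and $(\eta_i')$ be two independent copies of the family $(\omega_i)$. For $i=h,h-1,\dots,0$, compute $D_i$ from $\omega_{i+1},\dots,\omega_h$ and set
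$$\omega_i=(\eta_i\setminus D_i)\cup(\eta_i'\cap D_i),\qquad \omega_i'=(\eta_i'\setminus D_i)\cup(\eta_i\cap D_i).$$
Given the earlier steps, this exchanges the restrictions of two independent, identically distributed Poisson processes to a fixed set. Thus $(\omega_i)$ and $(\omega_i')$ are again two independent copies.

Consider the event that $r(v)=n$ for $(\omega_i)$ and that $\omega_i'\cap D_i=\varnothing$ for every $i$. Its probability is $\mathbb E^*[1\{r(v)=n\}e^{-\Lambda(v)}]$. On this event $\eta_i=\omega_i\setminus D_i$ for every $i$, so the tree built from $(\eta_i)$ has exactly $n$ vertices. Hence
$$\mathbb E^*\big[1\{r(v)=n\}e^{-\Lambda(v)}\big]\le\mathbb P^*(|T|=n).$$
Integrate over paths and apply (4) to both sides. ∎

**Lemma 6.** $\displaystyle\ \mathbb E\sum_{v\in T}e^{\Lambda(v)/2}\,|T|^{-2}\le4\chi\,\tau(z).$

*Proof.* Fix the path. For $j\ge0$, let $D_{ij}$ consist of the members of $D_i$ with size in $[2^j,2^{j+1})$, and let $\lambda_{ij}$ be its intensity. By Lemma 3,
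$$\lambda_{ij}\le\beta_j:=\sum_{2^j\le k<2^{j+1}}\ell_kz^k,\qquad \sum_j\beta_j=\log\tau(z).$$
Put $H_{ij}=1\{\omega_i\cap D_{ij}\ne\varnothing\}$, $H_j=\sum_iH_{ij}$ and $\gamma_j=\tfrac12e^{-\beta_j/2}$.

Given $\omega_{i+1},\dots,\omega_h$, the indicators $H_{i0},H_{i1},\dots$ are independent. With $u=e^{-\lambda_{ij}/2}$, the conditional mean of $e^{\lambda_{ij}/2}\gamma_j^{H_{ij}}$ equals
$$u+(1-u^2)\,e^{\lambda_{ij}/2}\gamma_j\le u+\tfrac12(1-u^2)\le1 .$$
Multiplying over $j$, with Fatou's lemma for the infinite product, and then over $i$ gives
$$\mathbb E^*\Big[e^{\Lambda(v)/2}\prod_j\gamma_j^{H_j}\Big]\le1. \tag{5}$$

We next show that $H_j\le2$. If $H_{ij}=H_{i'j}=1$ with $i'<i$, the subtree at $u_{i'}$ contains two disjoint branches of size at least $2^j$. Hence $N_{i'}>2^{j+1}$, and $D_{i''j}$ is empty for every $i''<i'$.

Moreover, $H_j=0$ unless $2^j\le|T|$, which leaves at most $\log_2|T|+1$ values of $j$. Therefore
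$$\prod_j\gamma_j^{H_j}\ge4^{-\log_2|T|-1}\,e^{-\sum_j\beta_j}=\frac1{4|T|^2\tau(z)} .$$
Insert this bound in (5) and apply (4). ∎

### C. Proof of Theorem 1

Lemma 2 gives the upper bound. For the lower bound, note that $\chi(z)=1+z\tau'(z)/\tau(z)$ is continuous on $[0,R)$ and that $\chi(0)=1$. By Lemma 4, $\chi(z)\to\infty$ as $z\uparrow R$. Choose $z$ with $\chi=2n$.

Lemma 4 gives $R-z\ge R(1-e^{-1/(16n^2)})\ge1/(90n^2)$. By (3),
$$\tau(z)\le180n^2\log(180n^2)\le2^{11}n^3 .$$
Lemma 4 also gives $\mathbb E|T|^2\le64n^3$. Let $E=\{|T|\ge n\}$. Since $\mathbb E[|T|\,;E]\ge n$, the Cauchy–Schwarz inequality yields $\mathbb P(E)\ge1/(64n)$.

On $E$ there is exactly one vertex $v$ with $r(v)=n$. Write $\Lambda=\Lambda(v)$ for this vertex. Then
$$1_E=\big(1_Ee^{-\Lambda}\big)^{1/5}\big(1_Ee^{\Lambda/2}|T|^{-2}\big)^{2/5}\big(|T|^2\big)^{2/5}.$$
Hölder's inequality and Lemmas 5 and 6 imply
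$$(64n)^{-5}\le n\,\mathbb P(|T|=n)\,\big(8n\tau(z)\big)^2\,(64n^3)^2 .$$
By Lemma 3,
$$c_nR^{n-1}\ge c_nz^{n-1}=\tau(z)\,\mathbb P(|T|=n)\ge\frac{2^{-48}n^{-14}}{\tau(z)}\ge2^{-59}n^{-17}. \qquad∎$$

### D. Proofs of the corollaries

Corollary 1 follows from (1) and Theorem 1 with $\alpha_d=2\pi/R$.

For Corollary 2, let $\tau$ be the series of the hard-core model on $\mathbb Z^D$, and let $A(t)=\sum_na_nt^n$. We first recall the argument of Dhar (1983) for the identity
$$z\tau(z)=A\big(z/(1-z)\big). \tag{6}$$
Let $I$ be the hard-core configuration at activity $y$ on a torus of even side, and put $t=-y/(1+y)$. For a set $S$ inside one parity class, with neighbourhood $N(S)$,
$$\mathbb P(S\subseteq I)=(-t)^{|S|}\,\mathbb P\big(I\cap N(S)=\varnothing\big).$$
By inclusion–exclusion, $G_S=(-1)^{|S|}\mathbb P(S\subseteq I)$ satisfies $G_\varnothing=1$ and $G_S=t^{|S|}\sum_{S'\subseteq N(S)}G_{S'}$. Removing the bottom layer shows that the generating functions of directed animals with source $S$ satisfy the same system. The system has a unique solution in formal power series. Taking $S=\{0\}$ and $y=-z$, and letting the torus grow, proves (6).

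We have $a_{j+k}\ge a_ja_k$, since one animal can be attached above the lexicographically first site in the top layer of another. Also $a_n\le c_n$ by (6). Thus $\alpha=\lim a_n^{1/n}$ exists in $[1,\infty)$, and $u_n=a_n/\alpha^n$ is supermultiplicative and at most $1$.

By (6), $c_m=\sum_k\binom{m-1}{k-1}a_k$. It follows that $1/R=1+\alpha$ and
$$c_mR^{m-1}=\alpha\,\mathbb E\,u_{1+B},\qquad B\sim\mathrm{Bin}(m-1,q),\quad q=\frac{\alpha}{1+\alpha}\ge\frac12 .$$
By Theorem 1 and Hoeffding's inequality, for every large $m$ there is $k$ with $|k-mq|\le m^{2/3}+1$ and $u_k\ge m^{-18}$.

For large $n$, take $m=\lfloor(n-3n^{2/3})/q\rfloor\le2n$. Then $1\le n-k\le n^{3/4}$, and $u_n\ge u_ku_{n-k}\ge n^{-19}u_{n-k}$. Since $19+\tfrac34\cdot76=76$, induction gives $u_n\ge\kappa n^{-76}$, where $\kappa$ is chosen to cover the small values of $n$. ∎

### E. Proof of Theorem 2

Let $n\ge2$ and $z\le1$. Let $\Psi\nu$ be the expected result of steps 2 and 3 of Algorithm 1 applied to $\nu$. Explicitly, if $g$ vanishes on multisets of more than $n$ points, then
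$$\int g\,d\Psi\nu=z\sum_{r\ge0}\frac1{r!}\int\nu^{\otimes r}(dB_1\cdots dB_r)\int_0^1\!ds\int\! f(y)\,dy\ g\big(\{y\}\cup(y+X)\big)\prod_{x\in X}\big(1-sf(y+x)\big),$$
where $X=B_1\cup\dots\cup B_r$. Write $\nu[k]$ for the mass of the multisets of size $k$.

The measures $\Psi^h0$ increase with $h$. By (2) and induction on $k$, for $k\le\min(h,n)$ and every $a$,
$$\int_{|B|=k}\ \prod_{x\in B}a(x)\ \Psi^h0(dB)=\ell_k(0,a)\,z^k .$$
In particular, $\Psi^n0[k]=\ell_kz^k$ and $|\Psi^h0|\le S(z):=\sum_{k\le n}\ell_kz^k$.

**One step.** For $j\ge0$ and a signed measure $\Delta$, there is an expansion
$$\Psi^j(\nu+\Delta)[k]=\Psi^j\nu[k]+\sum_{r=1}^n\frac1{r!}\int K_r\,d\Delta^{\otimes r},\qquad 0\le K_r\le n^r\big(1+|\Psi^j\nu|\big). \tag{7}$$
This is clear for $j=0$. For $j\ge1$, iterating the formula for $\Psi$ gives a sum over trees with $j$ generations, with multisets drawn from $\nu+\Delta$ attached to the last generation. Each of the $r$ multisets drawn from $\Delta$ has at most $n$ possible points of attachment. Deleting these multisets removes only factors in $[0,1]$ and preserves the size cutoff. What remains is a term of $|\Psi^j\nu|$, which proves (7).

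Condition on $\nu_h$, and suppose that $|\nu_h|\le L+1$ and $|\Psi^{j+1}\nu_h|\le L+1$. Put $M=e^{L+1}$. Then $\Delta=\nu_{h+1}-\Psi\nu_h$ is an average of $N$ independent centred measures, each of total variation at most $2M$.

Expand the second moment of $\int K_r\,d\Delta^{\otimes r}$ over $2r$ sample indices. A term vanishes if some index appears exactly once, and at most $N^rr^{2r}$ terms remain. The $L^2$ norm of this integral is therefore at most $\|K_r\|_\infty(2Mr/\sqrt N)^r$. Apply (7) with $\nu=\Psi\nu_h$ and use $r^r\le e^rr!$. For $\sqrt N\ge4eMn$, this gives
$$\big\|\Psi^j\nu_{h+1}[k]-\Psi^{j+1}\nu_h[k]\big\|_2\le\frac{4eMn(L+2)}{\sqrt N}. \tag{8}$$

**One run.** Assume $S(z)\le L$, and let $0<\eta\le n^{-2}$. Call step $h$ *good* if the difference in (8) is at most $\eta$ in absolute value for all $k\le n$ and $j\le n-h-1$.

If all steps before $h$ are good, telescoping shows that $\Psi^j\nu_h[k]$ is within $h\eta$ of $\Psi^{j+h}0[k]$ for all $j\le n-h$. Hence $|\Psi^j\nu_h|\le L+1$ for these $j$. The algorithm then does not abort, and (8) applies.

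By Chebyshev's inequality, a sample size $N$ polynomial in $n$, $e^L$ and $1/\eta$ makes all steps good with probability at least $1-1/(4n+4)$. On that event,
$$\sum_{k\le n}\big|\nu_n[k]-\ell_kz^k\big|\le n^2\eta\le1. \tag{9}$$

**Choice of $z$.** By (3),
$$S(R)\le4\log\tau\big(R(1-1/n)\big)\le L_0:=4\log\big(2en\log(2en)\big).$$
Set $L=e(L_0+2)$, so that $e^L$ is polynomial in $n$. Run Algorithm 1 at $z_i=e^{-1+i/n}$ for $i=0,1,\dots$, and stop as soon as $|\nu_n|>L_0+1$ or $i=n$.

We have $z_0\le R$ and $S(z_{i+1})\le eS(z_i)$. Thus, as long as (9) has held in the earlier runs, the next run satisfies $S(z_i)\le L$. With probability at least $3/4$, (9) holds in every run. The final $z$ then satisfies $S(z)>L_0$ or $z=1$. In both cases $z\ge R$.

**Output.** Estimate $c_nz^{n-1}$ by the coefficient of $u^{n-1}$ in $\exp\big(\sum_k\nu_n[k]u^k\big)$. By (9), the error is at most $Mn^2\eta$. Since $z\ge R$, Theorem 1 gives $c_nz^{n-1}\ge2^{-59}n^{-17}$. The choice $\eta=2^{-59}\varepsilon n^{-19}/M$ therefore gives relative error at most $\varepsilon$ for $c_n$, and hence for $b_n$. There are at most $n+1$ runs, each of polynomial expected cost. ∎
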